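\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}

\title{Semi-discrete optimal transport\\
in polylogarithmically many Newton steps}
\author{Claude}
\date{Autonomous unpublished manuscript}

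\begin{document}
\maketitle

\begin{abstract}
We show that the quadratic optimal transport map from any log-concave
source on $\R^d$ to $N$ points of equal mass can be computed to accuracy
$\eps$ in
\[
 O\bigl(d^2\log^2(dN)\log N+\log\log(1/\eps)\bigr)
\]
Newton steps, wherever the points lie. For unequal masses, $N$ is
replaced by the inverse of the smallest mass. In the plane, this gives a
nearly linear time algorithm for power diagrams with prescribed areas;
the best earlier bounds known to us at high accuracy are cubic in $N$.
The running time extends to all densities bounded above and below on a
convex polygon. The proof turns the Bochner identity behind recent
stability estimates for Brenier potentials into a bound on the error of a
Newton step. The algorithm lets cells vanish and restores them in
batches.
\end{abstract}

\section{Introduction and main results}
\label{sec:introduction}

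Let $\rho=f\dd x$ be a probability measure on $\R^d$, $d\ge2$, with
finite second moment, and let $y_1,\dots,y_N$, $N\ge2$, be distinct
points of $\R^d$, called \emph{sites}. To a vector of weights
$\psi\in\R^N$ we associate
\[
 \phi_\psi(x)=\max_i\,(x\cdot y_i+\psi_i),\qquad
 C_i(\psi)=\{x:x\cdot y_i+\psi_i=\phi_\psi(x)\},\qquad
 m_i(\psi)=\rho(C_i(\psi)).
\]
The cells $C_i(\psi)$ form a power diagram, and $\nabla\phi_\psi$ is the
optimal map from $\rho$ to $\sum_im_i(\psi)\delta_{y_i}$ for the
quadratic cost~\cite{Brenier}. Given a probability vector $\nu$ with
$\nu_*=\min_i\nu_i>0$, the \emph{semi-discrete transport problem} is to
solve $m(\psi)=\nu$. For $0<\eps\le1/4$, we call $\psi$ an
\emph{$\eps$-solution} if
\[
 \TV(m(\psi),\nu)\coloneqq\tfrac12\norm{m(\psi)-\nu}_1\le\eps.
\]
We study whether solving this problem to high accuracy is much harder
than computing a single diagram. In the plane, the question is whether
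nearly linear time suffices.

Aurenhammer, Hoffmann and Aronov~\cite{AHA} proved that solutions exist
and are the minimizers of a convex function with gradient $m-\nu$. The
coordinatewise method of Oliker and Prussner~\cite{OlikerProssner} needs
a number of updates polynomial in $N$ and $1/\eps$; see the survey of
M\'erigot and Thibert~\cite{MerigotThibert}. Large computations instead
use Newton's method, which is observed to need few iterations even for
very many sites~\cite{deGoes,LevyMohayaee}. Kitagawa, M\'erigot and
Thibert~\cite{KMT} proved the global convergence of a damped Newton
method. Their constants depend on the configuration of the sites and on
the smallest cell mass, and do not explain this speed.

Agarwal, Raghvendra, Shirzadian and Yao~\cite{ARSYfast} approximated the
transport cost within an additive error $\eps$ in time
$N^{O(d)}\log(1/\eps)$. They later obtained
$O(N^4\log N\log(1/\eps))$ in the plane~\cite{ARSYcombinatorial}.
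The cutting plane method of Lee, Sidford and Wong~\cite{LSW}, applied to
the convex formulation, uses $N$ diagrams and $N^3$ further operations,
up to logarithmic factors. These results allow general densities.
To our knowledge, however, no subcubic bound with polylogarithmic
dependence on $1/\eps$ was available even for the uniform measure on a
square.

Our starting point comes from the stability theory of optimal transport.
Letrouit and Manole~\cite{LetrouitManole} derived from a Bochner identity
a coercivity estimate for the linearized Monge--Amp\`ere equation that
does not involve the target. Wang and Wang~\cite{WangWang} reached all
log-concave sources with a weighted form of the identity, using the
negative log-density to control the tails. Han and Zhu~\cite{HanZhu}
applied the same kind of identity to proximal maps and moment measures.
For discrete targets, the sign in this identity corresponds to the
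log-concavity of the cell masses as functions of the weights. That
property was observed by Benamou, Carlier, M\'erigot and
Oudet~\cite{BCMO}, and a related concavity argument underlies the OpenAI
preprint~\cite{OpenAI}.

We read the identity as a bound on the error of a Newton step, valid for
every configuration of sites. The bound controls only the total mass that
the cells fail to receive, so a long step may empty some of them. We
accept these losses and restore the empty cells at a logarithmic number
of times, by a contraction argument adapted from~\cite{WangWang}. This
yields a polylogarithmic number of steps, and nearly linear time in the
plane.

\paragraph{AI use}
This paper was written by an AI model. The proofs have not been
independently refereed, and the algorithm has not been tested
numerically.

\subsection{Linearization error}

Until Section~\ref{subsec:bounded}, the source is log-concave:
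\begin{equation}\label{eq:source}
 f=Z^{-1}e^{-V},\qquad V\colon\R^d\to[0,\infty]
 \text{ convex and lower semicontinuous},\qquad \min V=0.
\end{equation}
We allow some, but not all, of the weights to equal $-\infty$; the
corresponding cells are empty. We call $\psi$ \emph{reduced} if
$m_i(\psi)>0$ for every $i$ in $I=\{i:\psi_i>-\infty\}$. Any $\psi$ can
be reduced, without changing $m(\psi)$, by assigning the weight $-\infty$
to the cells of mass zero. For reduced $\psi$, let $L=L(\psi)$ be the
graph Laplacian on $\R^I$ given by
\begin{equation}\label{eq:laplacian}
 (L\delta)_i=\sum_{j\in I\setminus\{i\}}w_{ij}(\delta_i-\delta_j),
 \qquad
 w_{ij}=\frac1{\abs{y_i-y_j}}
        \int_{C_i(\psi)\cap C_j(\psi)}f\dd\mathcal H^{d-1}.
\end{equation}
It is the derivative of $m$ at $\psi$; see
Appendix~\ref{sec:first-variation}. Vectors in $\R^I$ are extended by
zero when needed.

\begin{theorem}[Linearization error]
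\label{thm:linearization}
Let $\rho$ be log-concave, let $\psi$ be reduced, and put $m=m(\psi)$.
The kernel of $L$ consists of the constant vectors. For every
$\delta\in\R^I$, the numbers $q_i=(L\delta)_i/m_i$ satisfy
\begin{equation}\label{eq:upper}
 m_i(\psi+\delta)\le m_ie^{q_i},\qquad i\in I.
\end{equation}
If moreover $\max_iq_i\le1$, then
\begin{equation}\label{eq:remainder}
 \norm{m(\psi+\delta)-m-L\delta}_1\le2\sum_{i\in I}m_iq_i^2.
\end{equation}
\end{theorem}

A first consequence concerns the damped method of~\cite{KMT}. It starts
from weights $\psi^0$ with positive masses and fixes
$\kappa=\frac12\min_i\min\{m_i(\psi^0),\nu_i\}$. Each iteration solves
$L\delta=\nu-m$ and moves to $\psi+s\delta$. Here $s$ is the largest
number in $\{1,\frac12,\frac14,\dots\}$ for which all masses remain at
least $\kappa$ and $\norm{m-\nu}_2$ is multiplied by at most $1-s/2$.

\begin{proposition}[Damped Newton method]
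\label{prop:damped}
For a log-concave source, this method reaches $\norm{m-\nu}_2\le\eps$
within $O(\kappa^{-2}+\log\log(1/\eps))$ iterations, with an absolute
implied constant.
\end{proposition}

Both statements are proved in Section~\ref{sec:linearization}.

\paragraph{A Bochner interpretation}
Consider formally a smooth Brenier potential $\phi$ with conjugate
$\phi^*$. The analogue of $m(\psi+t\delta)$ is
$M_t=f(\nabla u_t)\det D^2u_t$, where $u_t=\phi^*-t\zeta$. Put
$T=(D^2\phi)^{-1}\nabla(\zeta\circ\nabla\phi)$ and
$q=-e^V\diver(e^{-V}T)$. At $t=0$ and at the point $\nabla\phi(x)$,
\[
 \partial_t\log M_t=q,\qquad
 -\partial_t^2\log M_t=\tr((DT)^2)+D^2V[T,T].
\]
The proof of~\cite[Lemma~9]{WangWang} rests on two facts about the last
expression. It is nonnegative, because $DT$ has real eigenvalues. Also,
by the identity in that proof with a constant multiplier, its integral is
at most $\int q^2\dd\rho$. Neither fact requires a bound on $D^2\phi$.
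Inequalities \eqref{eq:upper} and \eqref{eq:remainder} are these two
facts for a discrete target and a step of finite length.

\subsection{Number of Newton steps}

Since $\kappa\le1/(2N)$, the bound of Proposition~\ref{prop:damped} is at
best quadratic in $N$. We obtain a much smaller one by giving up the
requirement that all cells stay nonempty.

An affine substitution $x=Az+x_1$ turns power diagrams into power
diagrams, with sites $A^{\mathsf T}y_i$ and the same masses. By John's
theorem, we may therefore choose coordinates, depending only on the
source, in which the convex body $\{V\le1\}$ satisfies
\begin{equation}\label{eq:position}
 [-1,1]^d\subset\{V\le1\}\subset[-d^2,d^2]^d.
\end{equation}
The algorithm uses two operations. A \emph{Newton step} with growth
vector $g\in\R^N$ reduces $\psi$ and replaces it by $\psi+\delta$, where
\begin{equation}\label{eq:newton}
 (L\delta)_i=m_i(g_i-m\cdot g),\qquad i\in I.
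\end{equation}
The right-hand side sums to zero, so the system is solvable by
Theorem~\ref{thm:linearization}. A \emph{conjugation} over a convex body
$K$ replaces $\psi$ by the finite weights
\begin{equation}\label{eq:conjugation}
 \widehat\psi_i=\min_{x\in K}\,(\phi_\psi(x)-x\cdot y_i).
\end{equation}

\begin{theorem}[Number of Newton steps]
\label{thm:steps}
Let $\rho$ satisfy \eqref{eq:source} and \eqref{eq:position}. For
arbitrary sites and every $\nu$ with $\nu_*>0$, an explicit deterministic
algorithm finds an $\eps$-solution with
\[
 O\bigl(d^2\log^2(d/\nu_*)\log(1/\nu_*)+\log\log(1/\eps)\bigr)
\]
Newton steps and $O(\log(1/\nu_*))$ conjugations over a sublevel set of
$V$. The implied constants are absolute.
\end{theorem}

The algorithm and the proof are given in Section~\ref{sec:steps}.

\begin{remark}[Accuracy of the map]
If $\psi$ is an $\eps$-solution and $\psi^*$ an exact one, then
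$\nabla\phi_\psi=\nabla\phi_{\psi^*}$ outside a set of $\rho$-measure at
most $N\eps$, as in the work of Bansil and
Kitagawa~\cite{BansilKitagawa}. Indeed, order the sites by decreasing
$\psi_i^*-\psi_i$. When $\psi$ is replaced by $\psi^*$, the union of the
first $k$ cells grows, and it gains a mass of at most $\eps$. Almost
every point that changes cell enters one of these unions.
\end{remark}

\subsection{Running time}

We count operations on real numbers, including $\exp$ and $\log$, at unit
cost. The \emph{spread} of the sites is
$\Delta=\max_{i,j}\abs{y_i-y_j}/\min_{i\ne j}\abs{y_i-y_j}$.

\begin{theorem}[Running time]
\label{thm:time}
Let $\rho$ be uniform on a fixed convex polytope $\Omega\subset\R^d$.
A randomized algorithm finds an $\eps$-solution in expected time
\[
 O\Bigl(N^{\lceil d/2\rceil}\log^c\frac{\Delta}{\eps\nu_*}\Bigr),
\]
where $c$ is absolute and the implied constant depends only on $d$ and
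$\Omega$.
\end{theorem}

The proof is in Section~\ref{sec:time}. The factor $N^{\lceil d/2\rceil}$
is the worst-case size of one power diagram~\cite{Aurenhammer}. For $d=2$
it equals $N$, so the bound is optimal up to the logarithmic factor.

\subsection{Sources with bounded density}
\label{subsec:bounded}

Inequality \eqref{eq:upper} is tied to log-concavity. Other sources can
nevertheless be treated by solving a short sequence of problems with a
uniform source. No regularity of the density is needed.

\begin{theorem}[Bounded densities]
\label{thm:bounded}
Let $\rho$ and $\Omega$ be as in Theorem~\ref{thm:time}. Let
$\widetilde\rho$ be a probability measure with
$a\rho\le\widetilde\rho\le b\rho$, where $0<a\le1\le b$ are given, and
suppose that the $\widetilde\rho$-measure of a simplex can be evaluated
at unit cost. Then an $\eps$-solution for the source $\widetilde\rho$ can
be found in expected time
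\[
 O\Bigl(\frac ba\,N^{\lceil d/2\rceil}
        \log^{c+1}\frac{b\Delta}{a\eps\nu_*}\Bigr).
\]
\end{theorem}

The proof is in Section~\ref{sec:bounded}.

\begin{remark}[Vanishing densities]
If only $\widetilde\rho\le b\rho$ is known, we can apply
Theorem~\ref{thm:bounded} to $(1-\eps/2)\widetilde\rho+(\eps/2)\rho$ with
accuracy $\eps/2$. In the plane the time is still nearly linear in $N$,
but it contains a factor $b/\eps$. We do not obtain a polylogarithmic
dependence on $1/\eps$ for such sources.
\end{remark}

\section{Linearization error}
\label{sec:linearization}

The role of the pointwise sign in the Bochner identity is played by
Pr\'ekopa's theorem~\cite{Prekopa}: marginals of log-concave functions
are log-concave. The role of the integration by parts is played by the
conservation of mass.

\begin{proof}[Proof of Theorem~\ref{thm:linearization}]
For $i\in I$, the set $\{(x,t):x\in C_i(\psi+t\delta)\}$ is an
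intersection of half-spaces of $\R^{d+1}$. Hence
$t\mapsto\log m_i(\psi+t\delta)$ is concave, with values in
$[-\infty,0]$. By Lemma~\ref{lem:first-variation}, its right derivative
at zero is $q_i$. This gives \eqref{eq:upper}.

The coordinates of $E=m(\psi+\delta)-m-L\delta$ sum to zero. If
$q_i\le1$, then \eqref{eq:upper} gives
\[
 E_i\le m_i(e^{q_i}-1-q_i)\le m_iq_i^2.
\]
Since $\norm E_1=2\sum_i(E_i)_+$, we obtain \eqref{eq:remainder}.

Finally, suppose that $L\delta=0$. Then $m(\psi+t\delta)\le m$ for all
$t>0$, and equality holds because both are probability vectors. If
$\delta_i<\delta_j$ for some $i,j\in I$, then
\[
 0<m_i=m_i(\psi+t\delta)
 \le\rho\{x:x\cdot(y_i-y_j)\ge\psi_j-\psi_i+t(\delta_j-\delta_i)\}.
\]
The right-hand side tends to zero as $t\to\infty$. Thus $\delta$ is
constant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:damped}]
Let $r=\norm{m-\nu}_2>0$ be the current residual, and let
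$s\le\min\{1,\kappa^2/(16r^2)\}$. Then $sr\le\kappa/4$, so the step
$s\delta$ has $\abs{q_i}\le1/4$. By \eqref{eq:remainder},
\[
 \norm{m(\psi+s\delta)-(1-s)m-s\nu}_1
 \le\frac{2s^2r^2}\kappa
 \le\min\Bigl\{\frac{sr}2,\frac{s\kappa}8\Bigr\}.
\]
As $(1-s)m_i+s\nu_i\ge(1+s)\kappa$, such an $s$ passes both tests.

While $r>\kappa/4$, the accepted step is therefore at least
$\kappa^2/(32r^2)$, and $r^2$ decreases by at least $\kappa^2/64$.
Initially $r^2\le2$, so this happens at most $128\kappa^{-2}$ times.
Once $r\le\kappa/4$, the full step is accepted, and the next residual
$r'$ satisfies $2r'/\kappa\le(2r/\kappa)^2$. Since $2r/\kappa\le1/2$,
a further $O(\log\log(1/\eps))$ iterations suffice.
\end{proof}

\section{Number of Newton steps}
\label{sec:steps}

The algorithm alternates between a \emph{refill}, which gives every cell
a small positive mass, and a \emph{sweep} of Newton steps, which moves
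the masses about halfway to $\nu$. We begin with the refill. It uses the
reference weights
\[
 \psi^\circ_i=-\frac1N\sum_{j=1}^N\norm{y_i-y_j}_1,
\]
whose cells cannot be too small, however close the sites are.

\begin{lemma}[Reference diagram]
\label{lem:reference}
Each set $C_i(\psi^\circ)\cap[-1,1]^d$ contains a cube $Q_i$ of side
$2/N$.
\end{lemma}

\begin{proof}
Let $u(y)=N^{-1}\sum_j\norm{y-y_j}_1$. If $x\in\partial u(y_i)$, then
$x\cdot y_i-u(y_i)\ge x\cdot y_j-u(y_j)$ for every $j$, so
$x\in C_i(\psi^\circ)$. The set $\partial u(y_i)$ is the Minkowski
average of $N$ nonempty subsets of $[-1,1]^d$, namely the
subdifferentials of the summands. The one with $j=i$ is the whole cube.
\end{proof}

For $0<\gamma\le1/2$, set
\begin{equation}\label{eq:parameters}
 \lambda=2\log\frac{2^{d+1}}\gamma,\qquad
 \alpha=\frac\gamma{2(d+1)},\qquad
 \Lambda=\log2+\lambda+d\log\frac{d^2\lambda N}\alpha.
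\end{equation}
The refill of $\psi$ is $\psi'=(1-\alpha)\widehat\psi+\alpha\psi^\circ$,
where $\widehat\psi$ is the conjugation of $\psi$ over
$K=\{V\le\lambda\}$. Restricting to this sublevel set prevents a cell
from reappearing far out in the tails. The comparison of densities in the
next proof is the one used in~\cite[Lemma~8]{WangWang}.

\begin{lemma}[Refill]
\label{lem:refill}
Under \eqref{eq:source} and \eqref{eq:position}, the refill $\psi'$ of
any $\psi$ satisfies
\[
 \TV(m(\psi'),m(\psi))\le\gamma,\qquad
 \min_im_i(\psi')\ge e^{-\Lambda}.
\]
\end{lemma}

\begin{proof}
Let $V(x_0)=0$. Convexity gives $V((x+x_0)/2)\le V(x)/2$, and hence
$\int e^{-V/2}\dd x\le2^dZ$. It follows that
\[
 \rho(\R^d\setminus K)\le2^de^{-\lambda/2}=\gamma/2.
\]
Convexity also gives $x_0+(K-x_0)/\lambda\subset\{V\le1\}$. Thus $K$ is a
convex body with $\abs K\le(2d^2\lambda)^d$. Since
$1/2\le\rho(K)\le\abs K/Z$, we get $Z\le2(2d^2\lambda)^d$.

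Let $D_i\subset K$ be the nonempty set of minimizers in
\eqref{eq:conjugation}. On $K$ we have
$x\cdot y_j+\widehat\psi_j\le\phi_\psi(x)$ for all $j$, with equality for
$j=i$ on $D_i$. Therefore $D_i\subset C_i(\widehat\psi)$. Moreover,
$D_i\supset C_i(\psi)\cap K$, because
$\phi_\psi(x)-x\cdot y_i\ge\psi_i$ with equality on $C_i(\psi)$. The
inequalities defining a cell are jointly linear in the point and the
weights, and $Q_i\subset K$. Consequently,
\begin{equation}\label{eq:inclusion}
 (1-\alpha)D_i+\alpha Q_i\subset C_i(\psi')\cap K.
\end{equation}

The left-hand side contains a cube of side $2\alpha/N$, on which
$f\ge e^{-\lambda}/Z$. Hence
\[
 m_i(\psi')\ge\frac{e^{-\lambda}}2
 \Bigl(\frac\alpha{d^2\lambda N}\Bigr)^d=e^{-\Lambda}.
\]
Next fix $z\in Q_i$. Since $V\ge0$ and $V(z)\le1$, we have
$f((1-\alpha)x+\alpha z)\ge e^{-\alpha}f(x)$. A change of variables in
\eqref{eq:inclusion} now gives
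\[
 m_i(\psi')\ge(1-\alpha)^de^{-\alpha}\rho(D_i)
 \ge(1-\gamma/2)\,\rho(C_i(\psi)\cap K).
\]
The last quantity is also at most $m_i(\psi)$. Summing over $i$, we find
\[
 \TV(m(\psi'),m(\psi))=1-\sum_i\min\{m_i(\psi'),m_i(\psi)\}
 \le1-(1-\gamma/2)^2\le\gamma.\qedhere
\]
\end{proof}

We turn to the Newton steps, allowing for the errors that will arise in
Section~\ref{sec:time}. A \emph{step with growth vector $g$ and tolerance
$\eta\ge0$} is any update of the weights for which the old and new masses
satisfy
\begin{equation}\label{eq:tolerance}
 m_i'\le m_ie^{g_i-m\cdot g}+\eta,\qquad 1\le i\le N.
\end{equation}
By \eqref{eq:upper}, the Newton step \eqref{eq:newton} has tolerance
zero.

During a sweep, the actual masses $m$ follow a prescribed sequence of
positive probability vectors $p$. We measure their discrepancy by
\[
 \omega(m,p)=\min\{\omega\ge0:(1-\omega)m_i\le p_i\text{ for all }i\}
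 \in[0,1).
\]
This quantity can be small even when some of the $m_i$ vanish. Since
$m_i-p_i\le\omega(m,p)\,m_i$, we have $\TV(m,p)\le\omega(m,p)$. We also
write $\KL(p\mid p')=\sum_ip_i\log(p_i/p_i')$ and recall that
\begin{equation}\label{eq:chi}
 0\le\KL(p\mid p')\le\sum_i\frac{(p_i-p_i')^2}{p_i'}.
\end{equation}

\begin{lemma}[Tracking estimate]
\label{lem:tracking}
Let $p$, $p'$ be positive probability vectors, put $g_i=\log(p_i'/p_i)$,
and let $t\ge\max_ig_i$. If the probability vectors $m$, $m'$ satisfy
\eqref{eq:tolerance}, then
\[
 \omega(m',p')\le(1+t)\,\omega(m,p)+\KL(p\mid p')+\frac\eta{\min_ip_i'}.
\]
\end{lemma}

\begin{proof}
Note that $t\ge0$, and write $\omega=\omega(m,p)$. The vector
$p-(1-\omega)m$ is nonnegative and has total mass $\omega$, so its scalar
product with $g$ is at most $t\omega$. Since $p\cdot g=-\KL(p\mid p')$,
this means
\[
 (1-\omega)\,m\cdot g\ge-t\omega-\KL(p\mid p').
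\]
Put $A=\min\{1,(1-\omega)e^{m\cdot g}\}$. The inequality $e^s\ge1+s$
gives
\[
 A\ge1-(1+t)\omega-\KL(p\mid p').
\]
On the other hand, with $\eta'=\eta/\min_ip_i'$,
\[
 Am_i'\le(1-\omega)m_ie^{g_i}+\eta\le p_ie^{g_i}+\eta\le(1+\eta')p_i'.
\]
Thus $1-\omega(m',p')\ge A/(1+\eta')\ge A-\eta'$.
\end{proof}

The next lemma is the heart of the argument. We let the smallest
prescribed masses grow by a factor of at most $1+t$ per step, so a sweep
takes about $\Lambda/t$ steps. Each step loses a fraction of order $t^2$
of the mass moved so far, and by Lemma~\ref{lem:tracking} earlier losses
grow no faster than that mass. The total relative loss is then of order
$\Lambda t$.

\begin{lemma}[Sweep]
\label{lem:sweep}
Let $\Lambda\ge1$, $\sigma=e^{-\Lambda}$ and $n=\lceil100\Lambda^2\rceil$.
Suppose that $p=m(\psi)$ satisfies $\min_ip_i\ge\sigma$. Define $t>0$ by
$\sigma(1+t)^n=\sigma+1/2$, and set
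\[
 z_k=\sigma(1+t)^k,\qquad p^k=p+(z_k-\sigma)(\nu-p),\qquad 0\le k\le n.
\]
Starting from $\psi$, perform $n$ steps of tolerance $\eta$ with growth
vectors $g_i^k=\log(p_i^{k+1}/p_i^k)$, $0\le k<n$. Then
$\norm{g^k}_\infty\le1$, and the final masses $m^n$ satisfy
\[
 \TV(m^n,\nu)\le\frac58\TV(p,\nu)+\frac{2n\eta}{\sigma^2}.
\]
\end{lemma}

\begin{proof}
Since $\sigma\le1/2$, we have $\sigma\le z_k\le1$ and
$(1+t)^n\le e^\Lambda$. Thus $t\le e^{\Lambda/n}-1\le2\Lambda/n$, which
gives $t\le1$ and $3nt^2\le1/8$. The vectors $p^k$ lie on the segment
from $p^0=p$ to $p^n=(p+\nu)/2$, so $p_i^k\ge p_i/2\ge\sigma/2$. Their
increments are
\[
 p^{k+1}-p^k=tz_k(\nu-p).
\]

If $\nu_i\ge p_i$, then $p_i\ge\sigma(\nu_i-p_i)$, and therefore
\[
 z_k(\nu_i-p_i)\le p_i^k\le p_i^{k+1}\le(1+t)p_i^k.
\]
If $\nu_i<p_i$, then
\[
 \tfrac12(p_i-\nu_i)\le\tfrac12p_i\le p_i^{k+1}\le p_i^k\le p_i.
\]
In both cases $-\log2\le g_i^k\le t$. Put $\beta=\TV(p,\nu)$. The numbers
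$\abs{\nu_i-p_i}$ sum to $\beta$ over each of the two groups of indices,
so \eqref{eq:chi} yields
\[
 \KL(p^k\mid p^{k+1})
 \le t^2z_k^2\Bigl(\frac\beta{z_k}+2\beta\Bigr)\le3t^2z_k\beta.
\]

Let $m^k$ be the masses after $k$ steps, and let
$\omega_k=\omega(m^k,p^k)$, so that $\omega_0=0$. We divide the estimate
of Lemma~\ref{lem:tracking} by $z_{k+1}=(1+t)z_k$ and obtain
\[
 \frac{\omega_{k+1}}{z_{k+1}}
 \le\frac{\omega_k}{z_k}+3t^2\beta+\frac{2\eta}{\sigma^2}.
\]
Summing over $k$ and using $z_n\le1$ gives
$\omega_n\le\beta/8+2n\eta/\sigma^2$. The lemma follows from
$\TV(m^n,p^n)\le\omega_n$ and $\TV(p^n,\nu)=\beta/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:steps}]
Take $\gamma=\nu_*/24$, let $\Lambda$ be given by \eqref{eq:parameters},
and let $\sigma$, $n$ be as in Lemma~\ref{lem:sweep}. The algorithm is as
follows.
\begin{enumerate}
 \item Start from $\psi=\psi^\circ$.
 \item Repeat $J=\lceil3\log(8/\nu_*)\rceil$ times: refill, then perform
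 the sweep of Lemma~\ref{lem:sweep}.
 \item While $\TV(m(\psi),\nu)>\eps$, perform a step with growth vector
 $g_i=\log(\nu_i/m_i(\psi))$.
\end{enumerate}
For later use, we analyse it for steps of any tolerance
\begin{equation}\label{eq:eta}
 \eta\le\eta_0\coloneqq
 \min\Bigl\{\frac{\gamma\sigma^2}{6n},\frac{\eps^2\nu_*^2}4\Bigr\}.
\end{equation}

Let $\beta_j$ be the value of $\TV(m,\nu)$ after $j$ rounds of stage~2.
Lemmas~\ref{lem:refill} and~\ref{lem:sweep} give
\[
 \beta_{j+1}\le\frac58(\beta_j+\gamma)+\frac\gamma3
 \le\frac58\beta_j+\gamma.
\]
Since $\beta_0\le1$ and $\log(8/5)>1/3$, it follows that
\[
 \beta_J\le(5/8)^J+\frac{8\gamma}3\le\frac{\nu_*}8+\frac{\nu_*}9
 \le\frac{\nu_*}4.
\]

Now suppose that $\beta=\TV(m,\nu)$ satisfies $\eps<\beta\le\nu_*/4$.
Then $\abs{m_i-\nu_i}\le\nu_i/4$, so the growth vector of stage~3 is
well defined and $\norm g_\infty\le1$. Apply Lemma~\ref{lem:tracking}
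with $p=m$ and $p'=\nu$. By \eqref{eq:chi}, \eqref{eq:eta} and
$\norm{m-\nu}_2^2\le2\beta^2$, the next error satisfies
\[
 \beta'\le\frac{2\beta^2+\eta}{\nu_*}\le\frac{3\beta^2}{\nu_*}.
\]
Hence $3\beta'/\nu_*\le(3\beta/\nu_*)^2$. As $3\beta_J/\nu_*\le3/4$,
stage~3 ends after $O(\log\log(1/\eps))$ steps.

Finally, $2\le N\le1/\nu_*$ gives $\Lambda=O(d\log(d/\nu_*))$. Stage~2
uses $J$ conjugations and $Jn=O(\Lambda^2\log(1/\nu_*))$ steps, which is
the stated bound.
\end{proof}

\section{Running time}
\label{sec:time}

In this section and the next, $\rho$ is uniform on $\Omega$, and implied
constants may depend on $d$ and $\Omega$. Every sublevel set of $V$ used
above equals $\Omega$. The normalization \eqref{eq:position} changes the
spread by a bounded factor. Multiplying the sites and the weights by the
same positive number does not change the cells, so we may also assume
that
\[
 \Delta^{-1}\le\abs{y_i-y_j}\le1,\qquad i\ne j.
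\]
Let $R=\max_\Omega\abs x$, and let $S$ be the supremum of
$\int_Hf\dd\mathcal H^{d-1}$ over all hyperplanes $H$. At a point
$x\in C_i(\psi)\cap\Omega$ we have
$\psi_j-\psi_i\le x\cdot(y_i-y_j)\le R$. Therefore
\begin{equation}\label{eq:oscillation}
 \abs{\psi_i-\psi_j}\le R\qquad
 \text{whenever }m_i(\psi)>0\text{ and }m_j(\psi)>0.
\end{equation}
We write $\osc\delta$ for the difference between the largest and the
smallest coordinate of $\delta$.

The linear systems are solved by the theorem of Spielman and
Teng~\cite{SpielmanTeng}. Given a graph Laplacian $L$ of order at most
$N$ with $M$ nonzero entries, a vector $v=L\delta^*$ in its range and
$0<\xi\le1/2$, their algorithm returns $\delta$ with
\begin{equation}\label{eq:solver}
 \norm{L^{1/2}(\delta-\delta^*)}_2\le\xi\norm{L^{1/2}\delta^*}_2
\end{equation}
in expected time $O(M\log^{c_0}N\log(1/\xi))$, where $c_0$ is absolute.
To pass from \eqref{eq:solver} to a bound on the residual, we need the
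condition number of $L$. Theorem~\ref{thm:linearization} controls this
too.

\begin{lemma}[Conditioning]
\label{lem:conditioning}
Let $\psi$ be reduced, with $m_i(\psi)\ge\theta>0$ for all $i\in I$. Then
the nonzero eigenvalues of $L(\psi)$ lie between $\theta/(6R\sqrt N)$ and
$2NS\Delta$.
\end{lemma}

\begin{proof}
The upper bound follows from $w_{ij}\le S\Delta$. For the lower bound,
take an eigenvector $\delta$ with nonzero eigenvalue, scaled so that
$\norm{L\delta}_2=\theta/3$. Then $\abs{q_i}\le1/3$ and
$\sum_im_iq_i^2\le\theta/9$. By \eqref{eq:remainder},
\[
 m_i(\psi+\delta)\ge\theta-\frac\theta3-\frac{2\theta}9>0,
 \qquad i\in I.
\]
Applying \eqref{eq:oscillation} to $\psi$ and to $\psi+\delta$ gives
$\osc\delta\le2R$. The coordinates of $\delta$ sum to zero, so
$\norm\delta_2\le2R\sqrt N$. The eigenvalue equals
$\norm{L\delta}_2/\norm\delta_2$, and the bound follows.
\end{proof}

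\begin{lemma}[Geometric operations]
\label{lem:geometry}
The weights $\psi^\circ$ can be computed in time $O(N\log N)$. Given
$\psi$, a triangulation of the sets $C_i(\psi)\cap\Omega$, the vector
$m(\psi)$ and the conjugation over $\Omega$ can be computed in time
$O(N^{\lceil d/2\rceil}\log N)$. If $\psi$ is reduced, the same holds for
$L(\psi)$, which has $O(N^{\lceil d/2\rceil})$ nonzero entries.
\end{lemma}

\begin{proof}
For $\psi^\circ$, sort the sites along each coordinate and use partial
sums. The other claims follow from standard results on the polytope
\[
 P=\bigl\{(x,z)\in\Omega\times\R:
          \phi_\psi(x)\le z\le1+\max\nolimits_\Omega\phi_\psi\bigr\}.
\]
It is an intersection of $N+O(1)$ half-spaces in $\R^{d+1}$. Its faces,
together with a triangulation of them, have total size
$O(N^{\lceil d/2\rceil})$ and can be found in time
$O(N\log N+N^{\lceil d/2\rceil})$; see~\cite{Aurenhammer,Chazelle}. The
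lower faces project onto the cells and their interfaces within $\Omega$.
Adding volumes of simplices gives $m$ and $L$.

The weight $\widehat\psi_i$ is the minimum of the linear function
$z-x\cdot y_i$ over $P$. For $d=2$, each such minimum takes time
$O(\log N)$ after a linear preprocessing of $P$~\cite{DobkinKirkpatrick}.
For $d\ge3$, each is a linear program in fixed dimension and takes time
$O(N)$~\cite{Megiddo}; in that case $N^2\le N^{\lceil d/2\rceil}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:time}]
We run the algorithm of Section~\ref{sec:steps} with the tolerance
$\eta_0$ of \eqref{eq:eta}. All its growth vectors satisfy
$\norm g_\infty\le1$. Put $\theta=\eta_0/(70N)$. A step from weights with
masses $m$ is carried out as follows.

First assign the weight $-\infty$ to every site with $m_i<\theta$. Some
site remains, since $N\theta<1$, and the remaining cells can only grow.
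The new weights are thus reduced, and their masses $\overline m$ satisfy
\[
 \theta\le\overline m_i\le m_i+N\theta\quad(i\in I),\qquad
 \norm{\overline m-m}_1\le2N\theta.
\]
Let $L$ be their Laplacian, and put
$v_i=\overline m_i(g_i-\overline m\cdot g)$. Then $v$ is in the range of
$L$ and $\norm v_2\le2$. By Lemma~\ref{lem:conditioning}, the ratio of
any two nonzero eigenvalues of $L$ is at most
$\Gamma=12RSN^{3/2}\Delta/\theta$. Solve $L\delta=v$ in the sense of
\eqref{eq:solver}, with $\xi=\theta^2/(2\sqrt\Gamma)$, and add $\delta$
to the weights. The residual satisfies
\[
 \norm{L\delta-v}_2\le\xi\sqrt\Gamma\,\norm v_2\le\theta^2.
\]
For $i\in I$, it follows that
\[
 \frac{(L\delta)_i}{\overline m_i}
 \le g_i-\overline m\cdot g+\theta\le g_i-m\cdot g+3N\theta.
\]
Since $3N\theta\le1$, we have $e^{3N\theta}\le1+6N\theta$. Thus
\eqref{eq:upper} bounds the resulting masses by
\[
 m_i'\le(m_i+N\theta)(1+6N\theta)e^{g_i-m\cdot g}
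 \le m_ie^{g_i-m\cdot g}+9e^2N\theta.
\]
For $i\notin I$ we have $m_i'=0$. As $9e^2<70$, the step has tolerance
$\eta_0$.

Put $\mathcal L=\log(\Delta/(\eps\nu_*))$. In fixed dimension, each of
$\log N$, $\Lambda$, $\log(1/\theta)$ and $\log(1/\xi)$ is
$O(\mathcal L)$. By Lemma~\ref{lem:geometry}, a step or a refill
therefore takes expected time
$O(N^{\lceil d/2\rceil}\mathcal L^{c_0+1})$. By the proof of
Theorem~\ref{thm:steps}, there are $O(\mathcal L^3)$ of them. The theorem
follows with $c=c_0+4$.
\end{proof}

\section{Sources with bounded density}
\label{sec:bounded}

We apply mirror descent to the dual functional of $\widetilde\rho$, with
the dual functional of $\rho$ as the mirror map. The convergence argument
is the one for relatively smooth and relatively strongly convex
functions, due to Bauschke, Bolte and Teboulle~\cite{BBT} and to Lu,
Freund and Nesterov~\cite{LFN}. We give it in full because our inner
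problems are solved only approximately.

For $u,v\in\R^N$, define the Bregman divergence
\begin{equation}\label{eq:bregman}
 \begin{aligned}
 B(u,v)&=\int(\phi_u-\phi_v)\dd\rho-m(v)\cdot(u-v)\\
 &=\sum_i\int_{C_i(v)}\bigl(\phi_u(x)-x\cdot y_i-u_i\bigr)\dd\rho(x).
 \end{aligned}
\end{equation}
Define $\widetilde m$ and $\widetilde B$ in the same way from
$\widetilde\rho$. The last integrand is nonnegative, so
$0\le aB\le\widetilde B\le bB$. The first expression gives
\begin{equation}\label{eq:three-point}
 B(u,w)-B(u,v)-B(v,w)=(m(v)-m(w))\cdot(u-v),
\end{equation}
and likewise for $\widetilde B$. Fix $\psi^*\in\R^N$ with
$\widetilde m(\psi^*)=\nu$, which exists by~\cite{AHA}. All its cells
have positive $\rho$-measure.

\begin{lemma}[From divergence to masses]
\label{lem:bregman-mass}
For every $\psi\in\R^N$,
\[
 \TV(\widetilde m(\psi),\nu)\le2bN\sqrt{S\Delta\,B(\psi^*,\psi)}.
\]
\end{lemma}

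\begin{proof}
Let $E$ be the union of the sets $C_i(\psi)\cap C_j(\psi^*)$ with
$i\ne j$. The left-hand side is at most $\widetilde\rho(E)\le b\rho(E)$.
On $C_i(\psi)\cap C_j(\psi^*)$, the last integrand in \eqref{eq:bregman}
for $B(\psi^*,\psi)$ is the affine function
$h_{ij}(x)=x\cdot(y_j-y_i)+\psi_j^*-\psi_i^*$. For $s>0$, the slab
$\{0\le h_{ij}\le s\}$ has $\rho$-measure at most $S\Delta s$. Markov's
inequality therefore gives
\[
 \rho(E)\le N^2S\Delta s+\frac{B(\psi^*,\psi)}s.
\]
It remains to optimize over $s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
Put
\[
 B_*=\frac{\eps^2}{4b^2N^2S\Delta},\qquad
 \eps'=\min\Bigl\{\frac{\nu_*}{2b},\frac{aB_*}{4bR}\Bigr\}.
\]
Start from $\psi^\circ$. Given the current weights $\psi$, form
\[
 \nu'=m(\psi)+\frac{\nu-\widetilde m(\psi)}b.
\]
Since $\widetilde m\le bm$, this is a probability vector with
$\nu'\ge\nu/b$. By Theorem~\ref{thm:time}, compute an $\eps'$-solution
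$\psi^+$ for the source $\rho$ and the target $\nu'$, and take it as the
next iterate. Because $\eps'<\nu_*/b$, all its cells have positive mass.
In particular, $\psi^+\in\R^N$, and $\osc(\psi^*-\psi^+)\le2R$ by
\eqref{eq:oscillation}. Hence
\[
 \abs{(m(\psi^+)-\nu')\cdot(\psi^*-\psi^+)}\le2R\eps'.
\]

Identity \eqref{eq:three-point} for $\widetilde B$ gives
\begin{align*}
 (\nu-\widetilde m(\psi))\cdot(\psi^*-\psi^+)
 &=\widetilde B(\psi^+,\psi^*)+\widetilde B(\psi^*,\psi)
   -\widetilde B(\psi^+,\psi)\\
 &\ge aB(\psi^*,\psi)-bB(\psi^+,\psi).
\end{align*}
The same identity for $B$ then yields
\begin{align*}
 B(\psi^*,\psi)-B(\psi^*,\psi^+)-B(\psi^+,\psi)
 &=(m(\psi^+)-m(\psi))\cdot(\psi^*-\psi^+)\\
 &\ge\frac abB(\psi^*,\psi)-B(\psi^+,\psi)-2R\eps'.
\end{align*}
Thus
\[
 B(\psi^*,\psi^+)\le\Bigl(1-\frac ab\Bigr)B(\psi^*,\psi)+2R\eps'.
\]

The last integrand in \eqref{eq:bregman} is at most $\osc(u-v)$, so
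$B(\psi^*,\psi^\circ)\le2R$ by Lemma~\ref{lem:reference} and
\eqref{eq:oscillation}. After $k=\lceil(b/a)\log(4R/B_*)\rceil$
iterations, the divergence is therefore at most
\[
 2Re^{-ka/b}+\frac{2Rb\eps'}a\le B_*.
\]
By Lemma~\ref{lem:bregman-mass}, the last iterate is an $\eps$-solution
for $\widetilde\rho$.

Each iteration evaluates $\widetilde m$ on the triangulation of
Lemma~\ref{lem:geometry}. It also calls Theorem~\ref{thm:time} once, with
accuracy $\eps'$ and smallest target mass at least $\nu_*/b$. Both
$\log(4R/B_*)$ and $\log(b\Delta/(\eps'\nu_*))$ are
$O(\log(b\Delta/(a\eps\nu_*)))$, which gives the stated time.
\end{proof}

\appendix
\section{First variation of the cell masses}
\label{sec:first-variation}

Formula \eqref{eq:laplacian} for the derivative of $m$ is classical for
continuous densities on a compact convex set; see~\cite{KMT,MerigotThibert}.
We check it for log-concave densities and sites in arbitrary position.

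\begin{lemma}[First variation]
\label{lem:first-variation}
Let $\rho$ be log-concave, let $\psi$ be reduced, and let
$\delta\in\R^I$. Then, as $t\downarrow0$,
\[
 m(\psi+t\delta)=m(\psi)+tL\delta+o(t).
\]
\end{lemma}

\begin{proof}
Write $\ell_k(x)=x\cdot y_k+\psi_k$ for $k\in I$. Fix distinct
$i,j\in I$ and let $H=\{\ell_i=\ell_j\}$. Both sides of $H$ have positive
mass, so $H$ meets the interior of the convex set $\supp\rho$. Its
intersection with the boundary of that set is then
$\mathcal H^{d-1}$-null. Hence $f$ is continuous at almost every point of
$H$.

No third function $\ell_k$ agrees with $\ell_i$ on all of $H$. Otherwise
one of $\ell_i$, $\ell_j$, $\ell_k$ would be a strict convex combination
of the other two. Its cell would then lie in $H$, although $\psi$ is
reduced. Thus, at almost every $z\in H$, the density is continuous and
$\ell_k(z)\ne\ell_i(z)$ for all $k\in I\setminus\{i,j\}$.

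The set $E_{ij}(t)=C_i(\psi+t\delta)\cap C_j(\psi)$ lies in the slab
\[
 \{0\le\ell_j-\ell_i\le t(\delta_i-\delta_j)\},
\]
and so it is null if $\delta_i\le\delta_j$. Suppose that
$\delta_i>\delta_j$, and take $z$ as above. The normal to $H$ at $z$
crosses the slab along a segment of length
$t(\delta_i-\delta_j)/\abs{y_i-y_j}$. For small $t$, this segment is
contained in $E_{ij}(t)$ if $z\in C_i(\psi)\cap C_j(\psi)$, and is
disjoint from $E_{ij}(t)$ otherwise. A log-concave density is bounded by
$A_1e^{-A_2\abs x}$ for some $A_1,A_2>0$. Fubini's theorem and dominated
convergence therefore give, in all cases,
\[
 \rho(E_{ij}(t))=t\,w_{ij}(\delta_i-\delta_j)_++o(t).
\]
The lemma follows from
\[
 m_i(\psi+t\delta)-m_i(\psi)
 =\sum_{j\in I\setminus\{i\}}
   \bigl(\rho(E_{ij}(t))-\rho(E_{ji}(t))\bigr).\qedhere
\]
\end{proof}

\end{document}
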